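\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\Zp}{\ZZ_{(p)}}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathscr H}
\newcommand{\Hb}{\overline{\mathscr H}}
\newcommand{\DD}{\mathscr D}
\newcommand{\dif}{\mathfrak d}
\newcommand{\m}{\mathfrak m}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\divi}{\operatorname{div}}
\newcommand{\step}[1]{\par\medskip\noindent$\rhd$ \emph{#1}\par\nobreak\smallskip}

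\title{On the compactification of wild Hurwitz spaces\\ with varying ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be a prime, and let $\HH_{g,g',d}$ be the stack of all separable
morphisms of degree $d$ between smooth curves of genera $g$ and $g'$, the
wildly ramified ones included. For $d<2p$ we construct modular, log smooth
compactifications of this stack and of its loci with prescribed ramification,
over $\Zp$ and over $\FF_p$. The bound is sharp: in every degree $d\ge 2p$ the
moduli problem has points which cannot be smoothed. For rational functions
with prescribed different in characteristic $p$, a variant of the construction
works in every degree.
\end{abstract}

\section{Introduction}

This article is about compactifying Hurwitz spaces at the primes where a cover
can be wildly ramified, or can degenerate to an inseparable map. When the
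characteristic exceeds the degree, admissible covers do the job
(Harris and Mumford \cite{HM}, Mochizuki \cite{Moc}), and one can also let
branch points collide (Deopurkar \cite{Deo}). At smaller primes, stable maps
\cite{AO} and stable models of finite morphisms \cite{Liu} still give proper
stacks. But smooth covers need not be dense in them, and their singularities
are not under control. The difficulty is that $df$ vanishes on an inseparable
component, so that the limit of a family forgets its ramification.

Maugeais \cite{Mau} repaired this by factoring $df$ into a vertical and a
horizontal part, the latter being subject to a condition which he called
\emph{earnestness}. He obtained a modular compactification over $\ZZ_p$, with
explicit singularities, under three restrictions. The degree is $p$, the prime
$p$ is odd, and the stack $\HH_{g,g',p}$ is replaced by its stratification
$\HH^c_{g,g',p}$ according to the ramification type. The last restriction cuts
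the stack apart. For instance, a hyperelliptic curve over $\ZZ_2$ with good
reduction lies in no stratum.

Similar data were later studied for Berkovich curves by Cohen, Temkin and
Trushin \cite{CTT}, and Brezner and Temkin \cite{BT} proved a lifting theorem
for minimally wild covers. Hippold \cite{Hip1} defined logarithmic Hurwitz
spaces of degree $p$ with fixed ramification, and proved them log smooth when
$p=2$ and the target is rational. He expects extensions to higher genus and to
degrees not divisible by $p^2$. See \cite{Hip2} for a smoothness theorem on
twisted exact forms, and \cite{Tem} for an account of the subject.

We treat the whole Hurwitz stack together with its strata. Let $\Lambda$ be
$\Zp$ or $\FF_p$. Fix integers $g,g'\ge0$, $d\ge1$ and $m_1,\dots,m_n\ge0$ with
$2g-2+n>0$, and put $N=2g-2-d(2g'-2)$. Let $\HH$ be the $\Lambda$-stack of
fibrewise separable morphisms $f:X\to Y$ of degree $d$ between smooth proper
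curves of genera $g$ and $g'$, with disjoint sections $x_1,\dots,x_n$ of $X$
such that $\divi(df)=m_ix_i$ near $x_i$. If $\Lambda=\Zp$, we also ask that $f$
be constant on the divisor $(m_i+1)x_i$; this is automatic when $m_i<p$. For
$n=0$ we get all of $\HH_{g,g',d}$. For $d=p$ and $\sum m_i=N$ we get the
strata of \cite{Mau}, with their ramification points marked. Our results are
the following.

\begin{enumerate}
\item \emph{If $d<2p$, the stable earnest covers defined below form a proper
log smooth $\Lambda$-stack with finite diagonal, in which $\HH$ is open and
dense} (Theorem \ref{main}). It is Deligne--Mumford on the strata considered
by Maugeais, including for $p=2$. As a consequence, the stacks of all double
covers and of all triple covers have log smooth compactifications over $\ZZ$.
\item \emph{In every degree $d\ge2p$, some stable earnest covers are not limits
of smooth covers} (Theorem \ref{sharp}). So the range $d<2p$ is exact. The
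failure also occurs in degrees prime to $p$.
\item \emph{In characteristic $p$ and in every degree, the space of rational
functions with prescribed different exponents has a modular log smooth
compactification} (Theorem \ref{functions}). Here any power of $p$ may divide
the ramification indices.
\end{enumerate}

The second result concerns our moduli problem. It does not exclude a log smooth
compactification of another kind for $d\ge 2p$ and $g>0$, and we do not
construct one. We also do not compare our stacks with those of \cite{Mau} and
\cite{Hip1}. The factorisation of $df$ and the notion of earnestness are
Maugeais's, and their logarithmic formulation is close to Hippold's.

\smallskip

The article is organised as follows. In Section 2 we express earnestness by
means of an algebra which does not depend on coordinates.

Section 3 defines our covers. Earnestness turns out to be a generic condition,
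so nothing has to be imposed at the nodes. The stability condition allows the
unmarked ramification points to collide.

Section 4 proves a stable reduction theorem.

Section 5 shows that deformations are unobstructed. Regluing the source removes
every obstruction except a $p$-th power on each inseparable branch. Regluing
the target removes this $p$-th power on one sheet, which explains the bound
$d<2p$.

Section 6 proves the three results, and the appendix deals with algebraicity
and boundedness.

\medskip

\noindent{\bf Notation and conventions.}
Log structures are fine and saturated. We give $\FF_p$ the trivial log
structure and $\Zp$ the one generated by $p$. All log schemes lie over
$\Lambda$.

Log curves \cite{FKato} are proper, with connected nodal fibres, and their
marked points carry no log structure. We write $\omega_X$ for the relative log
differentials. Coordinates at a node are local sections $u,v$ of $M_X$ with
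$uv=\varpi\in M_S$. We use the same letter for a section of a log structure and
for the associated function. For $\gamma\in\Gamma(X,\overline M_X)$, the line
bundle $\OO(-\gamma)$ is locally generated by the lifts of $\gamma$ to $M_X$,
and it maps to $\OO_X$.

An \emph{artinian point} is a local artinian log ring $A$ with algebraically
closed residue field. Its maximal ideal is denoted by $\m$ and its residue
field by $k$. The \emph{branches} of a curve over $A$ at a closed point are the
factors of the punctured completion: $A((u))$ at a smooth point, $A((u))$ and
$A((v))$ at a node.

\section{The algebra of earnest pairs}

Let $A$ be an artinian point with $k$ of characteristic $p$, and let
$c,c^*\in A$ satisfy $cc^*=p$. Let $O$ be $A[[u]]$, $A((u))$, or an \'etale
$A[u]$-algebra with connected spectrum. Put $\Omega=O\,du$, and view
$O\oplus\Omega$ as a ring in which $\Omega$ has square zero.

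\begin{definition}
We denote by $\E(O)$ the $A$-submodule of $O\oplus\Omega$ generated by the
pairs
\[
(ch,dh)\qquad\text{and}\qquad \Phi(h)=(h^p,\,c^*h^{p-1}dh),\qquad h\in O.
\]
\end{definition}

One should think of these pairs as $(h,dh/c)$. The definition does not involve
$u$, and it is functorial in $O$ and in $A$.

\begin{lemma}\label{pairs}
\begin{enumerate}
\item $\E(O)$ is an $A$-subalgebra. If one of its elements is invertible in
$O\oplus\Omega$, the inverse lies in $\E(O)$.
\item If $O$ is $A[[u]]$ or $A((u))$, a pair
$(\sum a_iu^i,\sum b_iu^{i-1}du)$ lies in $\E(O)$ if and only if
\begin{equation}\label{rel}
ia_i=cb_i\quad\text{for }p\nmid i,\qquad\qquad
b_i=\frac ip\,c^*a_i\quad\text{for }p\mid i.
\end{equation}
In particular $\E(O)$ is closed for the $u$-adic topology.
\item If $O$ is \'etale over $A[u]$ and $z$ is a closed point, a pair lies in
$\E(O)$ if and only if its image lies in $\E(\widehat O_z)$.
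\end{enumerate}
\end{lemma}

For $c=p^r$, or for $c^*=0$, the relations \eqref{rel} are those by which
Maugeais defines earnestness.

\begin{proof}
Put $w=u^p$. Let $O_0\subset O$ be $A[[w]]$, $A((w))$, or the unique \'etale
$A[w]$-algebra with $O_0\otimes_{A[w]}A[u]=O$. The last one exists because
$A[w]\to A[u]$ is a universal homeomorphism. We have
$O=\bigoplus_{i=0}^{p-1}O_0u^i$. For $h\in O_0$ put
$\nabla h=(dh/dw)u^{p-1}du$, so that $dh=p\nabla h$. Let
\[
\E_0=\{(h,c^*\nabla h):h\in O_0\},\qquad \E_1=\{(ch,dh):h\in O\}.
\]
Then $\E_0$ is a subalgebra, and $\E_1$ is stable under multiplication by
$\E_0$ and by $\E_1$. So $\mathcal F=\E_0+\E_1$ is a subalgebra.

The map $\Phi$ is multiplicative, and it sends $u$ and $O_0$ into $\E_0$. It is
additive modulo $\E_1$: if $(h+l)^p=h^p+l^p+pP(h,l)$, the defect is
$(cc^*P,d(c^*P))$. Hence, for $h_i\in O_0$, the pair $\Phi(\sum h_iu^i)$ is
congruent modulo $\E_1$ to the element of $\E_0$ attached to $\sum h_i^pw^i$.
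These sums exhaust $O_0/\m O_0$. Therefore
$\E(O)\subset\mathcal F=\E(O)+\m\mathcal F$, and $\E(O)=\mathcal F$ because
$\m$ is nilpotent. If $h$ is a unit and $q$ is a large power of $p$, then
$(h,\theta)^q=(h^q,0)$ has inverse $\Phi(h^{-q/p})$. This proves (1).

Write $h=\sum_{i=0}^{p-1}h_iu^i$ and $\theta=\sum_{i=0}^{p-1}\theta_iu^idu$
with $h_i,\theta_i\in O_0$. We claim that $(h,\theta)\in\mathcal F$ if and only
if
\[
dh=c\theta\qquad\text{and}\qquad\theta_{p-1}=c^*\,dh_0/dw .
\]
These equations hold on $\E_0$ and on $\E_1$. For the converse, subtract an
element of $\E_0$ to get $h_0=\theta_{p-1}=0$. Since $p$ is nilpotent, $d$ is a
bijection from $\bigoplus_{i=1}^{p-1}O_0u^i$ to
$\bigoplus_{i=0}^{p-2}O_0u^idu$. So $\theta=dl$ with $l$ in the first sum, and
$dh=c\,dl$ gives $h=cl$.

The claim gives (2). It also gives (3): translate $u$ so that
$\widehat O_z=A[[u]]$, and note that $O\to\widehat O_z$ is injective.
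\end{proof}

\section{Basic properties of $\dif$-covers}

\begin{definition}[$\dif$-morphism]
A \emph{$\dif$-morphism} over a log scheme $S$ consists of
\begin{itemize}
\item a log $S$-morphism $f:X\to Y$ between log curves of genera $g$ and $g'$,
which sends smooth points to smooth points;
\item disjoint sections $x_1,\dots,x_n$ of the smooth locus of $X$, the
\emph{markings};
\item a section $\gamma\in\Gamma(X,\overline M_X)$ and a homomorphism
$\delta:f^*\omega_Y\to\omega_X\otimes\OO(-\gamma)$.
\end{itemize}
These data must satisfy the following conditions.
\begin{itemize}
\item[(D1)] The composite of $\delta$ with
$\omega_X\otimes\OO(-\gamma)\to\omega_X$ is $df$.
\item[(D2)] The homomorphism $\delta$ is non-zero at the nodes and at the
generic points of every fibre, and $\divi\delta=\sum m_ix_i+\Delta$, with
$\Delta$ effective and disjoint from the markings.
\item[(D3)] If $\Lambda=\Zp$, then $\gamma$ divides $p$ in $\overline M_X$, and
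$f$ is constant on each divisor $(m_i+1)x_i$.
\end{itemize}
It is a \emph{$\dif$-cover} if $f$ is finite of degree $d$ and sends nodes to
nodes. It is a \emph{$\dif$-function} if $\Lambda=\FF_p$, $g=0$, $Y=\PP^1_S$,
$\Delta=0$, and $(X,x_i,f)$ is a stable map of degree $d$.
\end{definition}

The divisor of $\delta$ has degree $N$. On a component of a geometric fibre,
$df$ is non-zero exactly when $\gamma$ is trivial at the generic point. At a
node of a $\dif$-cover there are coordinates $u,v$ on $X$ and $x,y$ on $Y$ with
\begin{equation}\label{node}
f^*x=u^e\alpha,\qquad f^*y=\epsilon v^e\alpha^{-1},\qquad
uv=\varpi,\qquad xy=\epsilon\varpi^e,
\end{equation}
where $e\ge1$, $\alpha$ is a unit, and $\epsilon$ is a unit of the base. After
exchanging the branches if necessary, $\gamma$ is the class of $cu^\mu$ with
$c\in M_S$ and $\mu\ge0$. We call $\mu$ the \emph{slope} from the $u$-branch to
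the $v$-branch, and $-\mu$ the slope in the other direction.

Suppose that the base is an artinian point $A$ of residue characteristic $p$.
On a connected component $U$ of the smooth locus of $X$, the section $\gamma$
is the class of some $c\in M_A$. Put $c^*=p/c\in M_A$ if $\Lambda=\Zp$, and
$c^*=0$ if $\Lambda=\FF_p$. Trivialising $\OO(-\gamma)|_U$ by $c$, we get a
homomorphism of $A$-algebras
\[
\psi:f^{-1}\OO_Y\to\OO_U\oplus\Omega_U,\qquad \psi(h)=(f^*h,\delta(dh)).
\]

\begin{definition}[Earnestness]
A $\dif$-morphism over $A$ is \emph{earnest} at a closed point $z\in U$ if
$\psi$ sends $\widehat\OO_{Y,f(z)}$ into $\E(\widehat\OO_{X,z})$. It is
\emph{earnest} if this holds at all smooth closed points. A $\dif$-morphism
over a locally noetherian base is earnest if its pull-back to every artinian
point of residue characteristic $p$ is earnest.
\end{definition}

Multiplying $c$ by a unit rescales the second components of $\psi$ and of $\E$
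in the same way, so the choice of $c$ is irrelevant. When $c$ is a unit, the
condition follows from (D1).

\begin{lemma}\label{generic}
\begin{enumerate}
\item Earnestness at $z$ can be checked on a single coordinate of $Y$ at
$f(z)$. It holds on all of $U$ as soon as it holds at one point of $U$.
\item If the $\dif$-morphism is earnest, then for every closed point $z$ of $X$
and every branch $A((u))$ at $z$, the map $\psi$ sends $\widehat\OO_{Y,f(z)}$
into $\E(A((u)))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion holds because $\E$ is a closed subalgebra. Let
$\Spec O\subset U$ be \'etale over $A[u]$, and suppose that it maps to an open
subset of $Y$ with \'etale coordinate $s$. By Lemma \ref{pairs}(3), earnestness
at any one of its points is equivalent to $\psi(s)\in\E(O)$. As $U$ is
connected, (1) follows.

For (2), let $h\in\OO_{Y,f(z)}$. By Lemma \ref{pairs}(3), $\psi(h)$ lies in
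$\E(O)$ for a small affine open subset $\Spec O$ of the component which carries
the branch. So it lies in $\E(A((u)))$. Such functions $h$ are dense in
$\widehat\OO_{Y,f(z)}$, and $\E(A((u)))$ is closed.
\end{proof}

\begin{definition}[Stability]
Consider a $\dif$-cover over an algebraically closed field, and a connected
subcurve $Z\subsetneq Y$. We call $Z$ \emph{superfluous} if, for $r=1$ or
$r=2$, the following conditions hold for every connected component $Z'$ of
$f^{-1}(Z)$.
\begin{enumerate}
\item[(i)] Both $Z$ and $Z'$ have arithmetic genus $0$, and each meets the rest
of its curve in exactly $r$ points.
\item[(ii)] If $r=2$, then $Z'$ contains no marking and no point of $\Delta$.
\item[(iii)] If $r=1$ and $Z'$ contains a marking, then it contains no other
marking and no point of $\Delta$.
\end{enumerate}
A $\dif$-cover is \emph{stable} if none of its geometric fibres has a
superfluous subcurve.
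\end{definition}

The next proposition is proved in the appendix. It makes no use of earnestness.

\begin{proposition}\label{algebraic}
The stable $\dif$-covers are classified by an algebraic stack $\DD$ with a log
structure. It is quasi-separated and of finite type over $\Lambda$, and it is
representable over the stack of underlying data $(f:X\to Y,x_1,\dots,x_n)$. The
same holds for $\dif$-functions.
\end{proposition}

The proof also gives the characteristic monoid $Q$ of $\DD$ at a geometric
point. It is the sharp fine saturated monoid with the following presentation.
There is a generator $\ell_z$ for each node $z$ of $X$, and a generator
$\gamma_C$ for each component $C$ of $X$. If $\Lambda=\Zp$, there are also
generators $\gamma_C^*$ and $\rho$. The relations are
\begin{equation}\label{monoid}
\begin{gathered}
e_z\ell_z=e_{z'}\ell_{z'}\quad\text{if $z$ and $z'$ lie over the same node of $Y$},\\
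\gamma_{C'}=\gamma_C+\mu\ell_z\quad\text{if $z$ has slope $\mu$ from $C$ to $C'$},
\qquad \gamma_C+\gamma_C^*=\rho .
\end{gathered}
\end{equation}
In addition $\gamma_C$, $\gamma_C^*$ and $\rho$ are set to zero when,
respectively, $c$, $c^*$ and $p$ are units at the point.

The open substack of $\DD$ on which $X$ is smooth and $\gamma$ is trivial is
$\HH$, with the log structure pulled back from $\Lambda$. It contains the open
substack $\DD^\circ$ on which the log structure is trivial.

\section{Degeneracy of $\dif$-covers}

\begin{theorem}\label{reduction}
Suppose that $d<2p$. Let $R$ be a discrete valuation ring with its divisorial
log structure, and let $K$ be its fraction field. Every object of
$\DD^\circ(K)$ extends to a stable $\dif$-cover over some discrete valuation
ring dominating $R$. Two extensions over $R$ are uniquely isomorphic.
\end{theorem}

\begin{proof}
By descent we may assume that $R$ is complete, with algebraically closed
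residue field. Let $f:X\to Y$ be the given cover. We call \emph{special} the
markings and the ramification points of $f$. A \emph{good model} is a finite
morphism $\mathcal X\to\mathcal Y$ of semistable models such that
\begin{itemize}
\item the nodes of $\mathcal X$ are the preimages of the nodes of $\mathcal Y$;
\item the special points specialise to smooth points;
\item no marking has the same specialisation as another special point.
\end{itemize}

\step{Extensions as $\dif$-covers are the same as good models.}
A $\dif$-cover over $R$ has an underlying good model, by (D2). Conversely, the
curves of a good model are log curves for their divisorial log structures, and
$f$ is a log morphism. Write $\divi(df)=H+G$, with $H$ horizontal and $G$
vertical. Since $H$ lies in the smooth locus, $G$ is Cartier. So $G$ is a
section $\gamma$ of $\overline M_{\mathcal X}$, and $df$ factors through a
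homomorphism $\delta$ with divisor $H$. No other choice satisfies (D1) and
(D2).

In (D3), the condition at the markings holds by flatness. It remains to see
that $G\le\divi(p)$ along each component on which $f$ is inseparable. As
$d<2p$, the morphism is purely inseparable of degree $p$ on such a component.
At a smooth point of it we have $f^*x=\sum a_iu^i$ with $a_p$ a unit, and the
equation of $G$ divides the coefficient $pa_p$ of $df$. So it divides $p$.

\step{Existence.}
We use the dictionary of \cite[\S5]{ABBR}, over the completed algebraic closure
of $K$. Semistable models of $Y$ correspond to \emph{semistable vertex sets}
$V\subset Y^{\mathrm{an}}$. These are the finite sets of points of type $2$
whose complement is a disjoint union of open discs and finitely many open
annuli. The discs correspond to smooth points and the annuli to nodes. The
morphism $f$ extends to a finite morphism of models exactly when the vertex set
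of $X$ is $f^{-1}(V)$. Such models descend to a finite extension of $K$.

By \cite[Theorem A]{ABBR}, for every finite set $D$ of points of $Y$ there is a
skeleton of $(Y,D)$ whose preimage is a skeleton of $(X,f^{-1}D)$. Taking for
$D$ the image of the special points, we obtain a good model. If its special
fibre has a superfluous subcurve $Z$, remove the vertices of $Z$ from $V$. This
contracts $Z$ and the connected components of its preimage to smooth points if
$r=1$, and to nodes if $r=2$. The result is again a good model. After finitely
many steps it is stable.

\step{Intersection of two vertex sets on the source.}
Let $V_1,V_2$ define good models. Put $W_j=f^{-1}(V_j)$ and $W=W_1\cap W_2$. We
show that $W$ is a semistable vertex set, that the special points lie in discs
of its complement, and that a disc containing a marking contains no other
special point.

Both $W_j$ contain the vertex set of the stable model of $(X,x_1,\dots,x_n)$.
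Let $\Gamma_0$ be the compact skeleton of that model. For a finite set $W'$ of
points of type $2$ containing its vertices, let $\Gamma(W')$ be the union of
$\Gamma_0$ and of the paths from $W'$ to $\Gamma_0$. Then $W'$ is semistable if
and only if it contains the branch points of the graph $\Gamma(W')$. A branch
point of $\Gamma(W)$ is a branch point of both $\Gamma(W_j)$. Hence $W$ is
semistable.

Let $\tau$ be the retraction of a special point to $\Gamma(W)$, and suppose
that $\tau\notin W$. Then $\tau$ is interior to an edge. For each $j$, it is
either a branch point of $\Gamma(W_j)$ or the retraction of the special point
to $\Gamma(W_j)$. In both cases $\tau\in W_j$, a contradiction. So the special
points lie in discs.

Suppose finally that a disc of $X^{\mathrm{an}}\setminus W$ contains a marking
and another special point. Their paths to $\Gamma_0$ merge at a point $\tau$ of
this disc. The two points lie in different discs of
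$X^{\mathrm{an}}\setminus W_j$, so $\tau\in\Gamma(W_j)$. Moreover $\tau$ is a
branch point of $\Gamma(W_j)$ or the retraction of one of the two points. Again
$\tau\in W_1\cap W_2$, a contradiction.

\step{Uniqueness.}
It suffices to prove that $V_1\subset V_2$ when $V_1$ defines a stable model.
Suppose that this fails. In the special fibre of the first model, let $Z$ be a
connected component of the union of the components indexed by
$V_1\setminus V_2$. It is a proper subcurve, since $W\ne\emptyset$.

Let $Z'$ be a connected component of $f^{-1}(Z)$. It is contracted in the model
defined by $W$. By the previous step it has arithmetic genus $0$, it meets the
rest of the curve in $r'\in\{1,2\}$ points, and it satisfies (ii) and (iii) for
$r'$. Every branch of a node on a component of $Z$ lifts to every component
above it. So $Z'\to Z$ is surjective, and a cycle in the dual graph of $Z$
would give a cycle in that of $Z'$. By L\"uroth's theorem, $Z$ therefore has
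arithmetic genus $0$. It meets the rest of the curve in $r$ points, with
$1\le r\le r'$.

Suppose that $r=1$ and $r'=2$. Then an annulus of $X^{\mathrm{an}}\setminus W$
maps finitely onto an open disc. Each point of its skeleton is interior to an
edge of $\Gamma(W_1)$ or of $\Gamma(W_2)$, and $f$ is injective on these edges
by \eqref{node}. Thus the skeleton maps to a path without backtracking in the
disc, and both ends of this path tend to the unique end of the disc. This is
impossible in a tree. Hence $r=r'$ for every $Z'$, and $Z$ is superfluous,
contrary to the stability of $V_1$.
\end{proof}

\section{Deformation theory of $\dif$-morphisms}

\begin{theorem}\label{lifting}
Let $\tilde A\to A$ be a strict small extension of artinian points. Every
earnest $\dif$-cover of degree $d<2p$ over $A$ lifts to an earnest $\dif$-cover
over $\tilde A$. Every earnest $\dif$-function over $A$, of any degree, lifts
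to an earnest $\dif$-function over $\tilde A$.
\end{theorem}

Let $\varepsilon$ generate the kernel of $\tilde A\to A$. We first lift the
data on a dense open set and at the remaining points, and then glue. We write
the proof for $k$ of characteristic $p$. In characteristic $0$ the section
$\gamma$ is trivial, and the same proof applies with $c=1$ and
$\E=\{(h,dh)\}$, all the coefficients $a_i$ below being free.

\subsection{Deformation of the smooth locus}

For a cover, choose a dense affine open subset $V$ of the smooth locus of $Y$,
with an \'etale coordinate $s$. Take it so small that $U=f^{-1}(V)$ has an
\'etale coordinate and contains no marking.

For a function, choose an affine coordinate $s$ on $\PP^1$ such that no
component is contracted to $\infty$, and put $V=\Spec A[s]$. Let
$U\subset f^{-1}(V)$ be a dense affine open subset of the smooth locus of $X$,
with an \'etale coordinate and without markings.

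Lift $U$ and $V$ to $\tilde U$ and $\tilde V$. On each component of $U$, the
pair $\psi(s)$ lies in $\E$. It lifts to an element of $\E$ over $\tilde A$,
because the generators of $\E$ lift. As $s$ is \'etale, this element defines
lifts of $f$ and $\delta$ on $\tilde U$. They satisfy (D1), and they are
earnest by Lemma \ref{generic}.

Let $z$ be a smooth closed point of $X\setminus U$, and let $x$ be a coordinate
at $f(z)$. The pair $\psi(x)$ is a solution of \eqref{rel}. Such a solution is
freely determined by the $b_i$ with $p\nmid i$ and the $a_i$ with $p\mid i$.
Lift these free coefficients, lifting $0$ to $0$.

If $z$ lies on the marking $x_j$, we choose $u$ to vanish along $x_j$. The
conditions at the marking then say that $b_{m_j+1}$ is a unit and that $b_i=0$
for $1\le i\le m_j$. If $\Lambda=\Zp$, they also say that $a_i=0$ in this
range. They are preserved by our lift, since $c^*=0$ when $\Lambda=\FF_p$.

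\subsection{Deformation of the nodes}

Let $z$ be a node. Write $\widehat\OO_{X,z}=A[[u,v]]/(uv-\varpi)$, with
$\gamma$ the class of $cu^\mu$ and $\mu\ge0$. For a cover we use \eqref{node},
and define $\beta$ by
\[
\delta(dx/x)=\alpha^{-1}\beta\,\frac{du}{u}\otimes cu^\mu .
\]
For a function we take a coordinate $x$ at $f(z)$, put $e=0$ and
$\alpha=f^*x$, and define $\beta$ by
$\delta(dx)=\beta\,\frac{du}{u}\otimes cu^\mu$.

Put $t_i=u^i$ for $i\ge0$ and $t_i=v^{-i}$ for $i\le0$, and expand
\[
\alpha=\sum_{i\in\ZZ}a_it_i,\qquad \beta=\sum_{i\in\ZZ}b_it_{i-\mu}.
\]
Let $\sigma(i)$ be $\mu$ for $i\le0$, $\mu-i$ for $0\le i\le\mu$, and $0$ for
$i\ge\mu$. Then $u^\mu t_{i-\mu}=\varpi^{\sigma(i)}t_i$. Put
$c_i=c\varpi^{\sigma(i)}$. On the $v$-branch, $\gamma$ is the class of
$c\varpi^\mu$. So by (D3) each $c_i$ divides $p$ in $M_A$ when $\Lambda=\Zp$,
and $c_i^*$ is defined as before.

\begin{lemma}\label{nodes}
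Condition {\rm(D1)} holds at $z$, and $\psi$ takes its values in $\E$ on both
branches, if and only if
\begin{equation}\label{relnode}
(e+i)a_i=c_ib_i\quad\text{for }p\nmid e+i,\qquad\qquad
b_i=\frac{e+i}{p}\,c_i^*a_i\quad\text{for }p\mid e+i .
\end{equation}
\end{lemma}

\begin{proof}
Condition (D1) reads $(e+u\partial_u-v\partial_v)\alpha=cu^\mu\beta$, that is,
$(e+i)a_i=c_ib_i$ for all $i$. For $p\mid e+i$, this follows from the second
relation in \eqref{relnode}.

On the $u$-branch, with the trivialisation $c$, we have
\[
\psi(x)=\bigl(u^e\alpha,\ u^{e+\mu}\beta\,du/u\bigr).
\]
On the $v$-branch, with the trivialisation $c\varpi^\mu$, the pair
\[
\bigl(v^{-e}\alpha,\ -v^{-e-\mu}\beta\,dv/v\bigr)
\]
is $\psi(\epsilon/y)$ for a cover, and $\psi(x)$ for a function. By Lemma
\ref{pairs}, $\psi$ takes its values in $\E$ exactly when these two pairs lie
in $\E$.

Let $p\mid e+i$. Apply \eqref{rel} to the exponent $e+i$ of $u$ in the first
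pair, and to the exponent $-e-i$ of $v$ in the second. We obtain the second
relation of \eqref{relnode}, multiplied by $\varpi^{\max(\mu-i,0)}$ and by
$\varpi^{\max(i-\mu,0)}$ respectively. One of these two factors is $1$.
\end{proof}

By Lemma \ref{generic}(2), our $\dif$-morphism satisfies \eqref{relnode}. Lift
$c$ and $\varpi$ to $M_{\tilde A}$. For a cover, lift also the element $xy$ of
$M_A$, once for each node of $Y$; this determines the lift of $\epsilon$ at
each node above it. Then lift the free coefficients, which are the $b_i$ with
$p\nmid e+i$ and the $a_i$ with $p\mid e+i$. By Lemma \ref{nodes}, we obtain
lifts of $f$ and $\delta$ at $z$ for which $\psi$ takes its values in $\E$ on
both branches.

\subsection{Gluing}

By formal patching \cite{BL}, a lift of $X$ is obtained from the pieces above
by choosing, for each branch at a point of $X\setminus U$, a lift
\[
j_U:\OO(\tilde U)\to\tilde A((u))
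\]
of the natural map. Such lifts exist by smoothness, and they form a torsor
under $\varepsilon\,k((u))\partial_u$. The coordinates at the nodes make the
result a log curve, and $\gamma$ extends uniquely. For a cover, $Y$ is lifted
in the same way, by maps $j_V:\OO(\tilde V)\to\tilde A((x))$.

On each branch of $X$ we now have two lifts of $\psi$ on $\OO(\tilde V)$. The
first, $\psi_1$, comes from $\tilde U$, and the second, $\psi_2$, comes from
the closed point. The lifts of $f$ and $\delta$ glue if $\psi_1=\psi_2$ on
every branch. As $s$ is \'etale, it suffices that $\psi_1(s)=\psi_2(s)$. Both
pairs lie in $\E$, by Lemma \ref{pairs}. So \eqref{rel} gives
\[
\psi_1(s)-\psi_2(s)=\varepsilon(a,\theta),\qquad (a,\theta)\in\E\bigl(k((u))\bigr).
\]

\step{Regluing the source.}
Changing $j_U$ by a vector field $\varepsilon\xi$ adds $(cl,dl)$ to
$(a,\theta)$, where $l=\langle\xi,\delta(ds)\rangle$. By (D2), the form
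$\delta(ds)$ is non-zero in $k((u))du$, so $l$ is arbitrary.

If $c$ is a unit, every element of $\E(k((u)))$ has the form $(cl,dl)$, and we
can cancel the discrepancy. If $c\in\m$, then \eqref{rel} shows that
$a\in k((u^p))$, and that $\theta$ is exact when $a=0$. It therefore remains
only to make $a$ vanish on the branches where $c\in\m$.

\step{Covers of degree less than $2p$.}
Fix a branch of $Y$. A branch of $X$ above it has $c\in\m$ exactly when the
extension $k((x))\to k((u))$ is inseparable. As $d<2p$, there is at most one
such branch, and its degree is $p$. On it, $f^*k((x))=k((u^p))$.

Changing $j_V$ by a vector field $\varepsilon\eta$ subtracts $f^*(\eta(s))$
from $a$, and $\eta(s)$ is an arbitrary element of $k((x))$. So we can make $a$
vanish on the inseparable branch. We then choose $j_U$ on each branch above the
given one, as in the previous step.

\step{Functions of arbitrary degree.}
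On each branch with $c\in\m$ write $a=h^p$, and put $h=0$ on the other
branches. The special fibre $X_k$ has genus $0$, so $H^1(X_k,\OO)=0$. Hence
there are $h_U\in\OO(U_k)$ and $h_z\in\widehat\OO_{X_k,z}$, for $z\notin U$,
such that $h=h_z-h_U$ on every branch.

Let $\GG_a$ act on $\PP^1$ by translation of $s$. Translate the lift of $f$ by
$\varepsilon h_U^p$ on $\tilde U$, and by $\varepsilon h_z^p$ at $z$. These
functions have zero differential, so the action transports $\delta$ and
preserves (D1) and (D2). The pair $\psi(s)$ changes by
$\varepsilon(h_U^p,0)$ or $\varepsilon(h_z^p,0)$. These pairs lie in $\E$
because $c^*=0$. After this change, $a=0$ on all the branches with $c\in\m$.

\medskip

In both cases the pieces glue to a $\dif$-morphism over $\tilde A$. It is
earnest on $\tilde U$, hence everywhere by Lemma \ref{generic}. This proves
Theorem \ref{lifting}. \qed

\section{Properties of the moduli space}

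\subsection{Covers of degree less than $2p$}

Let $\Hb$ be the schematic closure of $\DD^\circ$ in $\DD$, with the induced
log structure. The following proposition shows that it has a modular meaning.

\begin{proposition}\label{closure}
Let $\DD$ be the stack of stable $\dif$-covers of degree $d<2p$, or a stack of
$\dif$-functions. A morphism from a locally noetherian log scheme to $\DD$
factors through $\Hb$ if and only if the corresponding $\dif$-morphism is
earnest. Moreover $\Hb$ is log smooth over $\Lambda$.
\end{proposition}

\begin{proof}
It is enough to prove the first assertion over an artinian point $A$.

Suppose that $\Spec A$ maps to $\Hb$, with $k$ of characteristic $p$. The
morphism factors through a complete local noetherian ring $B$ with residue
field $k$, which is strict and flat over $\Hb$. The elements of $M_B$ are
non-zero-divisors in $B$. At a smooth point of the curve over $B$, condition
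(D1) gives $ia_i=cb_i$. For $p\mid i$ we deduce that
$c\,(b_i-\frac ipc^*a_i)=0$, and we may cancel $c$. So \eqref{rel} holds over
$B$, and hence over $A$.

Conversely, consider an earnest object over $A$, and choose a chart
$P=\overline M_A\to M_A$. If $\Lambda=\Zp$ and $k$ has characteristic $p$, then
$p$ is a unit multiple of a non-trivial element $\rho\in P$. There is then a
strict surjection onto $A$ from a ring
\[
B=W(k)[[P]][[T_1,\dots,T_r]]/(p-\lambda\rho),\qquad\lambda\text{ a unit}.
\]
In the other cases there is one from $B=k[[P]][[T_1,\dots,T_r]]$. By
\cite[Theorems 3.2 and 4.1]{KKato}, the ring $B$ is a log regular domain. In
particular the elements of $P$ are non-zero in $B$.

By Theorem \ref{lifting}, our object lifts compatibly to $B/\m_B^j$ for all
large $j$. Passing to a smooth chart of $\DD$, we get a morphism
$\Spec B\to\DD$ which extends the given one. It sends the sections of the log
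structure of $\DD$ to non-zero elements of $B$. So the generic point maps to
$\DD^\circ$, and the morphism factors through $\Hb$.

Theorem \ref{lifting} is now the infinitesimal criterion for the smoothness of
$\Hb$ over the stack of log structures of $\Lambda$. This is equivalent to log
smoothness \cite[Theorem 4.6]{Ols}.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $p$ be any prime and let $d<2p$. The stable earnest $\dif$-covers over
locally noetherian bases are classified by an algebraic stack $\Hb$ with a log
structure, which has the following properties.
\begin{enumerate}
\item It is proper over $\Lambda$ with finite diagonal, and it contains $\HH$
as a dense open substack.
\item It is log smooth over $\Lambda$. At a closed point of characteristic $p$
of a smooth chart, its strictly complete local ring is
\[
W(k)[[Q]][[T_1,\dots,T_r]]/(p-\lambda\rho)\quad\text{if }\Lambda=\Zp,\qquad
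k[[Q]][[T_1,\dots,T_r]]\quad\text{if }\Lambda=\FF_p .
\]
Here $\lambda$ is a unit and $Q$ is the monoid \eqref{monoid}.
\item If $d\le p$ and $\sum m_i=N$, it is a Deligne--Mumford stack.
\end{enumerate}
\end{theorem}

\begin{proof}
The modular description and the log smoothness are Proposition \ref{closure}.
The local rings are then given by \cite[Theorem 3.2]{KKato}. The objects of
$\HH$ are earnest, so $\HH$ is open in $\Hb$. It is dense because it contains
$\DD^\circ$.

The stack $\Hb$ is quasi-separated and of finite type. To prove that it is
separated and proper, it therefore suffices to check the valuative criteria on
discrete valuation rings $R$ whose generic point maps to the dense open
substack $\DD^\circ$ (see the refined noetherian criteria in \cite{Stacks}).
Such a morphism $\Spec R\to\DD$ lifts uniquely to a log morphism for the
divisorial log structure of $R$, and it factors through $\Hb$. So the criteria
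are Theorem \ref{reduction}.

By Proposition \ref{algebraic}, and because $f$ is flat and surjective over the
smooth locus of $Y$, the stabiliser of a geometric point embeds in
$\operatorname{Aut}(X,x_1,\dots,x_n)$. This group is affine since $2g-2+n>0$.
The stabiliser is also proper, so it is finite. This proves (1) and (2).

For (3), note that $\Delta=0$. By Proposition \ref{algebraic}, it suffices to
show that the underlying data of a geometric point have no infinitesimal
automorphism. Such an automorphism is a compatible pair of vector fields $\xi$
on $X$ and $\eta$ on $Y$, vanishing at the nodes and the markings. If $\xi=0$,
then $\eta=0$.

Suppose that $\xi$ is non-zero on a component above a component $E$ of $Y$.
Then it is non-zero on every component $C$ above $E$. Indeed, as $d\le p$,
either there is only one such component, or all of them are separable over $E$
and $\xi$ is the lift of $\eta\neq0$. If $E=Y$, this contradicts $2g-2+n>0$.
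Otherwise each $C$ is rational and carries at most two markings or branches of
nodes. So $E$ is a smooth rational curve with one or two nodes. If it has two,
it is superfluous. If it has one, it is superfluous unless some $C$ has two
nodes and no marking. Such a $C$ is \'etale over the affine line, with two
points at infinity whose ramification indices are less than $p$. This
contradicts the Riemann--Hurwitz formula.
\end{proof}

\begin{corollary}
Over $\ZZ[1/\lfloor d/2\rfloor!]$, with the log structure generated by $d!$,
the stack $\HH_{g,g',d}$ with $g\ge2$ is open and dense in a proper log smooth
algebraic stack with finite diagonal. For $d\le3$ this compactification is
defined over $\ZZ$.
\end{corollary}

\begin{proof}
Replace $p$ by $d!$ in (D3). Proposition \ref{algebraic} holds with the same
proof, and the formation of $\Hb$ commutes with localisation on the base. If
$d/2<p\le d$, then $d!/p$ is a unit of $\Zp$, and we recover Theorem
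\ref{main}. If $p>d$, then $\gamma$ is trivial and every finite map of degree
at most $d$ is separable. The proofs then apply as in characteristic $0$.
\end{proof}

\subsection{Covers of degree at least $2p$}

\begin{theorem}\label{sharp}
Let $d\ge2p$, and let $\Lambda$ be $\Zp$ or $\FF_p$. There are $g,g'\ge2$ with
$N=0$, and stable earnest $\dif$-covers of degree $d$ over $k=\overline\FF_p$,
which do not lie in the closure of $\HH_{g,g',d}$.
\end{theorem}

Since $N=0$, the stack $\HH_{g,g',d}$ classifies \'etale covers. So fixing the
ramification does not remove the failure.

\begin{proof}
Choose $\nu$ prime to $p$ such that $h=(p-1)(\nu-1)/2$ is at least $8$. Then
$2h-1\equiv-\nu$ is prime to $p$. Let $M$ be the number of integers prime to
$p$ between $1$ and $2h-1$. We have $M\ge h$. Put $g'=h+1$ and $g=dh+1$.

\step{A family of curves with an exact form.}
Let $\mathcal T\subset\mathcal M_{h,1}$ be the locus of pointed curves $(C,q)$
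over $k$ which carry an exact form $\omega_0$ with divisor $(2h-2)q$. It is not
empty: take $y^p-y=s^\nu$ and $\omega_0=ds$.

Let $F:C\to C^{(p)}$ be the relative Frobenius. The locally exact forms make up
the vector bundle $F_*\OO_C/\OO_{C^{(p)}}$, whose Euler characteristic is $0$.
Vanishing to order $2h-2$ at $q$ imposes $M-1$ conditions on its local
sections, also in families. So $\mathcal T$ is the locus where a flat family of
sheaves with Euler characteristic $1-M$ has a non-zero section. Such a
determinantal locus has codimension at most $M$. Hence the image of
$\mathcal T$ in $\mathcal M_h$ has dimension at least $3h-3-M$.

\step{The covers.}
Let $(C,q)\in\mathcal T$, put $E=C^{(p)}$, and let $E_1$ be an ordinary
elliptic curve. Form $Y$ by gluing a line $L$ to $E$ at $\infty=F(q)$, and to
$E_1$ at $0$. For $j=1,2$, let $D_j\to L$ be given by $y^p-y=P_j(s)$, where
$P_j$ has degree $2h-1$ and involves only exponents prime to $p$. We build
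$X\to Y$ from the following pieces.
\begin{itemize}
\item Above $E\cup L$, take the two sheets $C\cup D_1$ and $C\cup D_2$, where
$q$ is glued to the point at infinity of $D_j$. Add $d-2p$ copies of $E\cup L$.
\item Above $E_1$, take a connected \'etale cover of degree $d$. Glue it to the
$d$ points above $0\in L$.
\end{itemize}
The curve $X$ is connected. The only subcurve of $Y$ of genus $0$ is $L$, and
it is not superfluous because $D_1$ has positive genus.

Give $k$ the log structure generated by one element $\pi$. Put
$\mu=(p-1)(2h-1)$, and send $p$ to $\pi^{\mu+1}$ if $\Lambda=\Zp$. Give the two
nodes of $Y$ the parameter $\pi^p$. Since $k^*$ is divisible, we can choose the
parameters of the nodes of $X$ so that \eqref{node} holds. Let $\gamma$ be the
class of $\pi^\mu$ on the two copies of $C$, and let it be trivial on the other
components. Its slope from $D_j$ to $C$ is $\mu$.

On the separable components put $\delta=df$. The logarithmic different of
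$D_j\to L$ at infinity is $\mu$, so $\delta$ vanishes nowhere on these
components. On a copy of $C$, the map $F^*\omega_0^{(p)}\mapsto\omega_0$
defines an isomorphism
\[
F^*\bigl(\Omega_E(F(q))\bigr)\longrightarrow\Omega_C\bigl((1+\mu)q\bigr),
\]
because $p(2h-1)=2h-1+\mu$. Scale it to agree with the value of $\delta$ at the
node. We obtain a stable $\dif$-cover with $\divi\delta=0$, so that $X$ has
genus $g$. On $C$ we have $c=c^*=0$ in $k$. For a coordinate $x$ on $E$, the
function $f^*x$ is a $p$-th power. The form $\delta(dx)$ is a $p$-th power
times $\omega_0$, so it is exact. Thus the cover is earnest.

\step{Counting dimensions.}
Each $P_j$ depends on $M$ parameters. The curve $D_j$ has genus at least $2$,
so it has finitely many automorphisms. It therefore determines $P_j$ up to
finitely many choices and an affine change of $s$. The curves $C$, $D_1$ and
$D_2$ are components of the stable model of $X$. Hence these stable models fill
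a subset of $\overline M_g\otimes k$ of dimension at least
\[
(3h-3-M)+2(M-2)=3h+M-7>3h .
\]
On the other hand, $\HH_{g,g',d}$ is \'etale over $\mathcal M_{g'}$. The
closure of its image in $\overline M_g$ thus has fibres of dimension at most
$3g'-3=3h$ over $\Lambda$. So some of our covers lie outside the closure of
$\HH_{g,g',d}$.
\end{proof}

\begin{remark}
Each of the two sheets $C\cup D_j$, completed by a connected \'etale cover of
$E_1$ of degree $p$, is a limit of smooth covers by Theorem \ref{main}. So no
condition imposed on the sheets one at a time can single out the smoothable
covers in degree $d\ge2p$.
\end{remark}

\subsection{Rational functions of arbitrary degree}

Let $\Lambda=\FF_p$ and $\sum m_i=2d-2$. Let $\mathscr R$ be the stack of
separable morphisms $f:X\to\PP^1$ of degree $d$, where $X$ is smooth of genus
$0$ with disjoint markings $x_i$, and $\divi(df)=\sum m_ix_i$. The target is
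now fixed.

\begin{theorem}\label{functions}
For every prime $p$ and every degree $d$, the earnest $\dif$-functions over
locally noetherian bases are classified by a proper log smooth algebraic stack
over $\FF_p$ with finite diagonal. It contains $\mathscr R$ as a dense open
substack.
\end{theorem}

\begin{proof}
Here $\DD^\circ=\mathscr R$. By Proposition \ref{closure}, it remains to show
that the closure of $\mathscr R$ in $\DD$ is proper with finite diagonal. By
Proposition \ref{algebraic}, it is representable, quasi-separated and of finite
type over the stack of stable maps $\overline{\mathcal M}_{0,n}(\PP^1,d)$. The
latter is proper with finite diagonal in every characteristic \cite{AO}.

Consider a stable map over a discrete valuation ring, with generic fibre in
$\mathscr R$. The horizontal part of $\divi(df)$ is $\sum m_ix_i$, and it lies
in the smooth locus. As in the first step of the proof of Theorem
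\ref{reduction}, there is a unique choice of $\gamma$ and $\delta$ which makes
the stable map a $\dif$-function. The valuative criteria follow.
\end{proof}

\appendix
\section{Algebraicity and boundedness}

We prove Proposition \ref{algebraic}. For $\dif$-functions the steps about
stability are not needed, and there are no nodes on $Y$.

\step{Algebraicity.}
We use the theorem of Wise \cite[Theorem 1.1 and its first corollary]{Wise}. It
says that the log morphisms from a log curve to a log algebraic stack, locally
of finite presentation with quasi-compact and quasi-separated diagonal and with
affine stabilisers, are classified by an algebraic stack with a log structure.

Over the stack of pairs of log curves, this applies to $f$. It also applies to
$\gamma$, which is a log morphism to $\mathcal A=[\mathbb A^1/\GG_m]$. If
$\Lambda=\Zp$, we apply it instead to the pair $(\gamma,p/\gamma)$, which is a
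log morphism to $\mathcal A^2$ over $\mathcal A$. We then pass to the
saturation. The markings and the sections $\delta$ are classified by relative
schemes, and the remaining conditions are locally closed. All the data are
finitely presented. So we obtain an algebraic stack which is locally of finite
type.

\step{Stability is open.}
The unstable locus is constructible. Indeed, superfluous subcurves are detected
by the dual graphs, the genera, the markings, and the degrees of $\Delta$ on
the components.

Let $Z$ be superfluous in the generic fibre of a family over a discrete
valuation ring, extended so that the components and nodes are rational. The
closures of $Z$ and of the $Z'$ are families of nodal curves. They meet the
remaining components only along the closures of the given nodes. The closures
of the $Z'$ are disjoint, and they make up the preimage of the closure of $Z$.
The arithmetic genus, the markings and the degree of $\Delta$ are constant in
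these families. So the special fibre of the closure of $Z$ is superfluous.

\step{The number of components is bounded.}
Choose a rooted spanning tree in the dual graph of $Y$. Let $E$ be a component
other than the root. For a component $C$ above $E$, let $\kappa(C)\ge1$ be the
number of its nodes above the edge which leads from $E$ towards the root. Put
\[
\nu(E)=\sum_{C\to E}\bigl(g(C)+\kappa(C)-1\bigr)\ge0,
\]
where $g(C)$ is the geometric genus. The genus formula for $X$ gives
$g\ge1-d+\sum_E\nu(E)$.

Call $E$ \emph{exceptional} if it is the root, if $\nu(E)>0$, if it lies on an
edge outside the tree, or if it contains the image of a marking or of a point
of $\Delta$. There are at most $g+d+2g'+n+N$ exceptional components. A leaf
which is not exceptional is superfluous.

Let $E$ be bivalent and neither exceptional nor superfluous. Then there are
strictly more nodes above its edge away from the root than above its edge
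towards the root. So chains of such components have length less than $d$. This
bounds the number of components of a stable $Y$, and hence that of $X$. The
underlying data therefore lie in a quasi-separated stack $\mathscr N$ of finite
type.

\step{The slopes are bounded.}
The degree of $\OO(-\gamma)$ on a component $C$ is minus the sum of the slopes
leaving $C$. It is also the degree on $C$ of
$f^*\omega_Y\otimes\omega_X^{-1}(\divi\delta)$, so it is bounded.

Consider a node with positive slope towards a component $C_0$. Use a local
homomorphism $\overline M_S\to\NN$ to view the $\gamma_C$ as integers, and let
$X_0$ be the union of the $C$ with $\gamma_C\ge\gamma_{C_0}$. All the slopes
leaving $X_0$ are negative, and the given node contributes one of them. Their
sum is minus the degree of $\OO(-\gamma)$ on $X_0$. So the given slope is
bounded.

\step{The morphism $\DD\to\mathscr N$.}
Quasi-compactness, quasi-separatedness and representability can be checked over
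the members of a finite stratification of a smooth chart of $\mathscr N$, and
after an \'etale cover. We may thus work over a reduced scheme $T$ on which the
dual graphs and the local degrees $e_z$ are constant. At the nodes we have
coordinates with $uv=0$ and $xy=0$. The log structure of $T$, which comes from
$X$, $Y$ and $\Lambda$, has a chart $P$. It is freely generated by the
parameters of the nodes, and by $\rho$ if $\Lambda=\Zp$.

Over $T$ the slopes are locally constant, and they take finitely many values.
Fix them. Let $Q'$ be the sharp fine saturated monoid defined by the relations
\eqref{monoid} alone. Map $P$ to $Q'$ by sending the parameter of $f(z)$ to
$e_z\ell_z$. Write $\mathcal A_P$ for the quotient of $\Spec\ZZ[P]$ by its
torus; it classifies homomorphisms from $P$ to the characteristic monoid
\cite[Proposition 5.17]{Ols}. The sections $\gamma$ with the given slopes,
together with the relations between the parameters of the nodes, are then
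classified by $T\times_{\mathcal A_P}\mathcal A_{Q'}$.

The morphism $f$ has at most one logarithmic lift. It has one exactly when
$\varpi_{f(z)}=\epsilon_z\varpi_z^{e_z}$ in the log structure for every node
$z$, where $\epsilon_z\in\OO_T^*$ is the product of the leading coefficients of
$f$ on the two branches. This is a closed condition. The choice of $\delta$
adds a relative scheme of finite type. So $\DD\times_{\mathscr N}T$ is
quasi-separated and of finite type, and its characteristic monoids are those
described in Section 3.

Finally, the cokernel of $P^{\mathrm{gp}}\to Q'^{\mathrm{gp}}$ is generated by
any one of the $\gamma_C$. The stabilisers of
$T\times_{\mathcal A_P}\mathcal A_{Q'}$ therefore act faithfully, by scalars,
on $\OO(-\gamma)$. As $\delta\ne0$, no non-trivial element of them fixes
$\delta$. Hence $\DD\to\mathscr N$ is representable. \qed

\end{document}
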